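\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\defn}{\medskip\noindent{\bf Definition:} }

\begin{document}

\title{On Hyperbolic Extensions of Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\to F\to G\to\Gamma\to1$ be an exact sequence of finitely generated groups with $F$ free and nonabelian. We prove that $G$ is hyperbolic if and only if every nontrivial conjugacy class of $F$ has finite stabilizer in $\Gamma$ and the stabilizer of every free factor is undistorted in the Outer space of that factor. Equivalently, $\Gamma$ is hyperbolic and the logarithm of the least stretch factor of each of its elements is at least a fixed multiple of the translation length. No irreducibility is assumed.
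\end{abstract}

\maketitle

\section{Introduction}

Extending work of Bestvina, Feighn and Handel \cite{BF,BFH}, Brinkmann determined which extensions of a free group by $\mathbb Z$ are hyperbolic.

\medskip
\noindent{\bf Theorem} \cite{Br} {\it The mapping torus of an automorphism $\phi$ of a finitely generated free group is hyperbolic if and only if no positive power of $\phi$ fixes a nontrivial conjugacy class.}
\medskip

Mitra's analog of the Scott--Swarup theorem \cite{Mi}, like its later generalizations, starts from a hyperbolic extension and studies its subgroups. We address the question that comes first: for an arbitrary quotient group, which extensions of a free group are hyperbolic?

Let $1\to F\to G\to\Gamma\to1$ be exact, with $F$ free of finite rank at least two and $\Gamma$ finitely generated. Write $|\gamma|$ for word length in $\Gamma$ and $|\gamma|_\infty=\lim|\gamma^n|/n$. Write $\|g\|$ for cyclically reduced length in $F$, and put $\|g\|_\gamma=\|\gamma^{-1}g\gamma\|$, using any lift of $\gamma$ to $G$. Free factors are nontrivial, and $F$ counts as one. For a free factor $A$, let $\Gamma_A$ be the stabilizer of its conjugacy class. Set
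\[
\psi_A(\gamma)=\log\sup_{1\ne g\in A}\frac{\|g\|_\gamma}{\|g\|},
\qquad
\lambda_{\min}(\gamma)=\inf_{1\neq g\in F}\ \liminf_{n\to\infty}\|g\|_{\gamma^n}^{1/n}.
\]
For $\gamma\in\Gamma_A$, the number $\psi_A(\gamma)$ is the Lipschitz distance by which $\gamma$ moves a base point in the Outer space of $A$. The number $\lambda_{\min}(\gamma)$ is the least stretch factor of the automorphism $g\mapsto\gamma^{-1}g\gamma$.

\medskip
\noindent{\bf Theorem \ref{main}} {\it The following are equivalent.
\begin{enumerate}
\item $G$ is hyperbolic.
\item Every nontrivial conjugacy class of $F$ has finite stabilizer in $\Gamma$, and for every free factor $A$ there are $c_A,C_A>0$ such that $\psi_A(\gamma)\ge c_A|\gamma|-C_A$ for all $\gamma\in\Gamma_A$.
\item $\Gamma$ is hyperbolic, and there is $c>0$ with $\log\lambda_{\min}(\gamma)\ge c|\gamma|_\infty$ for all $\gamma\in\Gamma$.
\end{enumerate}}
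\medskip

Condition (2) tests a factor only against the elements that preserve it. It asks for no uniformity in $A$, and it does not assume that $\Gamma$ is hyperbolic. Condition (3) says that over a hyperbolic base, hyperbolicity can be read off from the free-by-cyclic subgroups of $G$.

Mosher \cite{Mo} showed that $\Gamma$ is hyperbolic if $G$ is. Mj and Sardar \cite{MS} showed that over a hyperbolic base, hyperbolicity of $G$ amounts to a flaring condition, which must hold uniformly over all geodesics of $\Gamma$ and all long segments of $F$. Dowdall and Taylor \cite{DT} verified flaring for purely atoroidal subgroups of $Out(F)$ that quasi-isometrically embed in the free factor graph. That condition is not necessary. Uyanik \cite{Uy}, Ghosh \cite{Gh} and Ghosh--G\"ultepe \cite{GG} treat groups generated by high powers of possibly reducible automorphisms. For closed surface groups a characterization is known by \cite{FM,Ha,BBKL}; there, reducible elements of infinite order cannot occur. Condition (3) is modelled on the eigenvalue criterion of Kassel and Potrie \cite{KP} for Anosov representations.

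We sketch the proof that (2) implies (1). If flaring fails, averaging along the offending geodesics gives an invariant measure on the space of geodesics of $\Gamma$. A generic geodesic has an ending lamination. We show that part of this lamination has the property on which \cite{Mi} rests: it lies in a free factor $A$, and no finitely generated subgroup of infinite index in $A$ carries a leaf (Sections 3 and 4). Hence a long leaf segment contains generators of a finite index subgroup of $A$, and it cannot collapse quickly when $A$ is long. Subfactor projections show that many of these factors become exponentially long along the original geodesics, and a count then gives a contradiction (Sections 2 and 5).

\section{Traces and Towers}

If $F$ has rank two, the class of the commutator is preserved up to inversion, so (2) forces $\Gamma$ to be finite and $G$ to be hyperbolic. In proving that (2) implies (1) we may therefore assume that $F$ has rank at least three.

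Fix a finite symmetric set $S\subset G$ whose image generates $\Gamma$, and generate $G$ by $S$ and a basis of $F$. The coset $\gamma F$ spans a tree $X_\gamma$ in the Cayley graph, on which $F$ acts with translation lengths $\|g\|_\gamma$. A {\it path} is a sequence $(\gamma_t)$ in $G$ with $\gamma_{t+1}\in\gamma_tS$. It is a {\it geodesic} if its image in $\Gamma$ is one. We call $t$ the time, and write $X_t$ and $\|g\|_t$. Right multiplication gives $F$-equivariant uniform quasi-isometries $X_t\to X_{t\pm1}$.

The boundary of every free cocompact simplicial $F$-tree $Y$ is identified with $\partial F$, so a line (a pair of distinct ends) is realized in each such tree. We write $Y(A)$ for the minimal subtree of a subgroup $A$. Segments are nonempty finite unions of edges, and $|\cdot|$ denotes their length.

\defn A {\bf block} $\sigma$ is a pair of disjoint infinite closed subsets of $\partial F$, called its sides. Its {\bf trace} $\sigma^Y$ is the union of the edges of $Y$ that separate the two sides. Equivalently, these are the edges lying on every line from one side to the other. The trace is a segment or is empty. We write $\sigma^t=\sigma^{X_t}$.
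\medskip

Write $\tau\preceq\sigma$ if each side of $\tau$ contains a side of $\sigma$. Then $\tau^Y\subset\sigma^Y$ for all $Y$. A segment $\sigma\subset X_t$ is regarded as the block whose sides are the sets of ends beyond its two endpoints, so that $\sigma^t=\sigma$. We use three facts.

\smallskip
(T1) If $\tau$ is a subsegment of $\sigma^t$, then $\tau\preceq\sigma$.

(T2) Two segments of a line in $X_t$ with no common edge have traces with no common edge. Indeed, their sides can be labelled $P_1,P_1'$ and $P_2,P_2'$ so that $P_1\subset P_2$ and $P_2'\subset P_1'$. Every vertex of $X_t$ branches, so $P_1'\cap P_2\neq\emptyset$. No edge can separate both pairs.

(T3) By stability of quasigeodesics there is $\kappa\ge2$ with the following properties. The realizations of a line at consecutive times can be identified by $\kappa$-bi-Lipschitz maps within $\kappa$ of the quasi-isometries above. We make these identifications, and write $d_t$ for length along the line at time $t$. The trace of a segment at an adjacent time contains all of it except end pieces of length $\kappa$. In particular, for every block,
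\[ |\sigma^{t\pm1}|\ge|\sigma^t|/\kappa-2\kappa. \]

For a basis $\A$ of a free group $A$ acting on an $\mathbb R$-tree $T$, put
\[ \mu(\A,T)=\inf_{y\in T}\sum_{a\in\A}d(y,ay). \]
By Serre's lemma, there is a point that each $a\in\A$ moves by at most the largest translation length in $\A\cup\A\A$. If a finite set $B$ generates a subgroup of finite index in $A$, then a fixed power of each element of $\A\cup\A\A$ is a word in $B$. So there is $c>0$ such that
\begin{equation}\label{disp}
\max_{g\in B}d(x,gx)\ge c\,\mu(\A,T)\quad\text{for every $A$-tree $T$ and every $x\in T$.}
\end{equation}

\defn Let $A$ be a free factor of rank at least three. A {\bf tower} in $A$, of height $L$ and constant $c$, consists of blocks $\sigma_1,\dots,\sigma_L$ whose sides are clopen subsets of $\partial A$, together with finite sets $1\in B_j\subset A$ and bases $\A_j$ of $A$ for $2\le j\le L$. We require that $B_j,\A_j$ satisfy \eqref{disp}, and that $g\sigma_{j-1}\preceq\sigma_j$ for all $g\in B_j$. The {\bf level} $p(Y)$ is the number of $j$ with $\sigma_j^Y\ne\emptyset$. The {\bf size} is $\mu(Y)=\min_j\mu(\A_j,Y)$.
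\medskip

The level depends only on $Y(A)$, and it makes sense for any free simplicial $A$-tree.

\begin{lemma}\label{level}
(a) If $Y(A)$ and $Y'(A)$ collapse onto a common nontrivial free splitting of $A$, then $|p(Y)-p(Y')|\le1$.

(b) Let $f:Y\to Y'$ be equivariant. Suppose it maps each line with ends in $\partial A$ into the $b$-neighborhood of the line with the same ends. If $|p(Y)-p(Y')|\ge2$, then $c\,\mu(Y')\le2b$.
\end{lemma}

\begin{proof}
(a) If $x$ is a vertex of $\sigma_{j-1}^Y$, then $B_jx\subset\sigma_j^Y$. By \eqref{disp}, applied to the splitting, $\sigma_j^Y$ contains an edge that is not collapsed. The corresponding edge of $Y'$ induces the same partition of $\partial A$, so $\sigma_j^{Y'}\neq\emptyset$. The claim follows by symmetry.

(b) For some $j$, the trace of $\sigma_{j-1}$ is nonempty in one tree and the trace of $\sigma_j$ is empty in the other. Suppose $\sigma_{j-1}^{Y'}\ne\emptyset$ and $\sigma_j^Y=\emptyset$. Then $|\sigma_j^{Y'}|\ge c\mu(Y')$. The convex hulls of the sides of $\sigma_j$ meet in $Y$, so they are within $2b$ of each other in $Y'$, as required.

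Suppose instead that $x\in\sigma_{j-1}^Y$ and $\sigma_j^{Y'}=\emptyset$. Choose $g\in B_j$ with $d(fx,gfx)\ge c\mu(Y')$. Every line of $Y'$ joining the sides of $\sigma_j$ passes within $b$ of both $fx$ and $gfx$. These lines have no common edge, so $d(fx,gfx)\le2b$.
\end{proof}

\begin{theorem}[{\cite[Main Theorem and Lemma 4.10]{BF2}}]\label{color}
The conjugacy classes of free factors of $F$ have a finite coloring with the following property. Let $A,A'$ be nonconjugate factors of the same color. As $Y$ ranges over the trees for which $Y(A)/A$ embeds in $Y/F$, the trees $Y(A')$ form a set of uniformly bounded diameter in the free splitting complex of $A'$.
\end{theorem}

We give $F$ a color of its own. For each basis $\A_j$ of a tower, fix an extension to a basis of $F$, and let $Y_j$ be its Cayley tree. The next statement is a quantitative version, for towers, of Behrstock's inequality \cite{Be,BF2}.

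\begin{prop}\label{compare}
For each $c>0$ there is an integer $C$, independent of heights, with the following property. Take towers of constant $c$ in factors $A,A'$ of the same color. Let $\mu,\mu'$ be their sizes, $Y_j$ the Cayley trees of the first, and $p'$ the level of the second. If $X=X_\gamma$ satisfies $|p'(X)-p'(Y_j)|\ge C$ for all $j$, then $\mu(X)\ge2\mu'(X)$.
\end{prop}

\begin{proof}
Choose $j$ and a vertex of $X$ realizing $\mu(X)$. Map $Y_j$ equivariantly to $X$, sending the base vertex to this vertex and edges to geodesics. Subdivide so that edges map to edges, and factor the map into Stallings folds of pairs of unit edges:
\[ Y_j=Y^0\to Y^1\to\cdots\to X. \]
Let $H_k\subset Y^k/F$ be the image of the subrose of $A$. Its number of edges $|H_k|$ is nonincreasing, and $|H_0|=\mu(X)$. A half-completed fold collapses onto both adjacent trees, so $p'$ changes by at most $2$ at each step.

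We claim that there is a uniform $C_0$ such that $Y^k(A')$ projects into $H_k$ whenever $|p'(Y^k)-p'(Y^0)|>C_0$. If $A'$ is conjugate to $A$, it always projects into $H_k$. Otherwise, suppose that $Y^k(A')$ covers an edge $e$ outside $H_k$. Since $A$ is a free factor of $\pi_1H_k$, we can replace $H_k$ by a rose in which $A$ is embedded. The new tree and $Y^k$ both collapse onto the splitting dual to $e$, on which $A'$ acts nontrivially. Theorem \ref{color} and Lemma \ref{level}(a) now bound $|p'(Y^k)-p'(Y^0)|$. This proves the claim.

Consider the steps after the last $k$ with $|p'(Y^k)-p'(Y^0)|\le C_0$. A fold maps each line into the $1$-neighborhood of the corresponding line. If it is not injective on $Y^k(A')$, it identifies two edges of $H_k$. So Lemma \ref{level}(b) applies to $Y^k\to Y^l$ with $b=|H_k|-|H_l|$. Whenever the levels of these trees differ by at least $2$, we get
\[ |H_k|-|H_l|\ge c\mu'(Y^l)/2\ge c\mu'(X)/2. \]
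If $C\ge C_0+3+12/c$, there are at least $4/c$ consecutive such intervals $[k,l]$. Summing over them gives $|H_0|\ge2\mu'(X)$.
\end{proof}

We also need a counting lemma, in the spirit of \cite{BBF}.

\begin{lemma}\label{count}
Let $I$ and $\Sigma$ be finite subsets of a set $Z$, and let $p_t:Z\to\mathbb R$ be given for $t\in I$. Suppose that for all $t\ne t'$ in $I$ and all $x\in Z$,
\[ |p_t(x)-p_t(t')|\le C\quad\text{or}\quad|p_{t'}(x)-p_{t'}(t)|\le C. \]
If each $p_t$ takes three values on $\Sigma$ that are pairwise more than $10C$ apart, then $|I|\le|\Sigma|$.
\end{lemma}

\begin{proof}
Consider sequences $u_0,\dots,u_k$ in $I$, with consecutive terms distinct, such that $|p_{u_i}(u_{i-1})-p_{u_i}(u_{i+1})|>2C$ for $0<i<k$. By induction on $i$ we have $|p_{u_i}(u_l)-p_{u_i}(u_{i-1})|\le C$ for all $l<i$. Hence no term repeats. If $t$ ends a longest sequence, all the values $p_t(t')$ with $t'\ne t$ lie in an interval of length $4C$. Removing $t$ and repeating, we order $I$ as $t_1,t_2,\dots$ so that, for each $i$, the values $p_{t_i}(t_j)$ with $j>i$ lie in an interval of length $4C$.

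Choose $a_i,b_i\in\Sigma$ whose $p_{t_i}$-values are more than $3C$ from this interval and more than $10C$ from each other. Join them by an edge, for $i=1,2,\dots$ in turn. We show inductively that after step $i$ the graph is a forest, and that for $j>i$ the function $p_{t_j}$ varies by at most $2C$ on each component. Before step $i$, the points $a_i$ and $b_i$ therefore lie in distinct components. On both of these, $p_{t_i}$ stays more than $C$ from $p_{t_i}(t_j)$ for every $j>i$. So $p_{t_j}$ is within $C$ of $p_{t_j}(t_i)$ on their union, which completes the induction. A forest on $\Sigma$ has at most $|\Sigma|$ edges.
\end{proof}

\section{Filling Laminations}

In this section $A$ is a free group of finite rank at least two. A {\it lamination} is a nonempty closed set of lines, called leaves, invariant under $A$ and under reversal. A finitely generated subgroup $H$ {\it carries} a line if both ends lie in one translate of $\partial H$. Every lamination is carried by a canonical smallest free factor system \cite[Corollary 2.6.5]{BFHa}. It {\it fills} if this system is $A$ itself.

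For an $\mathbb R$-tree $T$, let $\widehat T$ be the union of its completion and its boundary. We give $\widehat T$ the observers' topology, generated by the directions, that is, the components of complements of points. It is compact and Hausdorff, and its connected subsets are convex. We collect the known results that we need.

\begin{theorem}\label{trees}
Let $T$ be a minimal very small $A$-tree with dense orbits.
\begin{enumerate}
\item[(i)] \cite{GL,LL} Arc stabilizers are trivial. Point stabilizers are finitely generated, and they are nontrivial for only finitely many orbits of points. There are bases $\A$ with $\mu(\A,T)$ arbitrarily small.
\item[(ii)] \cite{LL,CHL1,CHL2} The orbit maps extend to a continuous equivariant surjection $\Q:\partial A\to\widehat T$, injective over $\partial T$. The set $L(T)$ of lines whose ends have the same image is the set of limits of axes of elements $g_n\neq1$ with $\|g_n\|_T\to0$.
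\item[(iii)] \cite{CH} If $x\in\widehat T$ has stabilizer $H$, then $\Q^{-1}(x)\setminus\partial H$ is a finite union of $H$-orbits. Only finitely many orbits of points have three or more preimages.
\item[(iv)] Suppose the action is free, and no proper free factor acts with dense orbits on its minimal subtree. Then $T$ is indecomposable \cite{Re2}. Consequently no finitely generated subgroup of infinite index carries a leaf of $L(T)$ \cite{Re1}. Moreover $L(T)$ consists of one minimal lamination and finitely many orbits of further leaves, each end of which is an end of a leaf of the minimal lamination \cite{CHR}.
\end{enumerate}
\end{theorem}

Call $P\subset\partial A$ {\it saturated} for a lamination $\Lambda$ if no leaf has exactly one end in $P$. For finitely many closed leaves the next lemma is well known; see \cite{CM}.

\begin{lemma}\label{sat}
If $\Lambda$ fills, no nonempty proper clopen set $P\subset\partial A$ is saturated.
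\end{lemma}

\begin{proof}
Suppose $P$ is saturated. Choose a finite subtree $\Delta$ of the Cayley tree such that the ends of each complementary component lie on one side of $P$. Let $k>\operatorname{diam}\Delta$. A segment of length $k$ has a terminal edge pointing away from $\Delta$, so all leaves through it lie on the same side of $P$.

Form the graph whose vertices and edges are the leaf segments of lengths $k$ and $k+1$. The group $A$ acts freely and cocompactly on it. The stabilizers of its components are finitely generated, fall into finitely many conjugacy classes $H_i$, and carry all leaves. The side of $P$ is constant on each component, so $P$ separates no translate of any $\partial H_i$. Thus $P$ defines a nonzero class in $H^1(A;\mathbb ZA)$ that restricts to zero on each $H_i$. By Swarup's relative version of Stallings' theorem \cite{Sw} (see also \cite[IV.7]{DD}), such a class yields a nontrivial free splitting in which every $H_i$ is elliptic. So $\Lambda$ does not fill.
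\end{proof}

Let $H\ne1$ be finitely generated and of infinite index in $A$. It acts freely and properly on $O=\partial A\setminus\partial H$, with a compact open fundamental domain $O_0$. Say that $\Lambda$ has {\it bounded overlap} with $H$ if the leaves not having both ends in $\partial H$ meet the convex hull of $\partial H$ in segments of bounded length. These leaves then have both ends in $O$. Moreover there is a finite symmetric set $1\in D\subset H$ such that a leaf with one end in $hO_0$ has its other end in $hDO_0$. By compactness, $\Lambda$ has bounded overlap with $H$ if $H$ carries no leaf.

\begin{prop}\label{canon}
Let $T$ be as in Theorem \ref{trees}, with nonfree action, and let $\Lambda\subset L(T)$ fill. Suppose that either every leaf or no leaf of $\Lambda$ is carried by a point stabilizer. Then $(T,\Lambda)$ canonically determines a nonempty finite set of nontrivial conjugacy classes of $A$.
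\end{prop}

\begin{proof}
Let $x$ have stabilizer $H\ne1$. Distinct point stabilizers intersect trivially, so in either case $\Lambda$ has bounded overlap with $H$. We shall construct a canonical locally finite graph on which $H$ acts freely, with finitely many orbits of edges, and in which some component has nontrivial stabilizer. The nontrivial elements that realize the least displacement of a vertex then form finitely many conjugacy classes. The union of these over the finitely many orbits of $x$ is the required set.

By Theorem \ref{trees}(iii), the set $E=\Q^{-1}(x)\cap O$ is closed and discrete in $O$, and it has finitely many $H$-orbits. The rest of $O$ is partitioned into the open saturated sets $O_d=\Q^{-1}(d)$, where $d$ is a direction at $x$. The group $H$ permutes these directions freely. The leaves with ends in $E$ make $E$ into a locally finite graph. If this graph has an infinite component, we use it.

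Otherwise let $e\subset E$ be a component, and consider compact open sets $V\subset O$ with $V\cap E=e$. The points of $V$ joined by a leaf to a point outside $V$ form a compact set that misses $E$. So this set meets $O_d$ only for $d$ in a finite set $N(V)$. Let $N(e)=\bigcap_VN(V)$. For two such sets $V,V'$, the symmetric difference is compact and misses $E$. Hence $(V\setminus O_d)\cup(V'\cap O_d)$ is again such a set. After finitely many such replacements we obtain $V_e$ with $N(V_e)=N(e)$. Choose the $V_e$ equivariantly.

Form the bipartite graph that joins each $e$ to the directions in $N(e)$. It is canonical, and it has finitely many orbits of edges. Suppose that $H$ acts freely on its set of components. Write $[e]$ and $[d]$ for components. Define a map $\varphi$ from $O$ to the free abelian group on the components by $\varphi=[e]$ on $e$, and
\[ \varphi(y)=[d]+\sum_{e:\,y\in V_e}([e]-[d])\qquad(y\in O_d). \]
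The family $(V_e)$ is locally finite, so $\varphi$ is locally constant, including at points of $E$. It is equivariant, and its coefficients sum to $1$. It takes equal values at the two ends of a leaf, because $[e]=[d]$ whenever $V_e$ separates the ends of a leaf in $O_d$.

Only finitely many components occur in $\varphi(O_0)$. Since $H$ permutes the components freely, the set where a given component has nonzero coefficient is compact. It is also open and saturated, and it is nonempty for some component. This contradicts Lemma \ref{sat}.
\end{proof}

\begin{prop}\label{indec}
Let $T$ be as in Theorem \ref{trees}, with free action. Then $L(T)$ has finitely many minimal sublaminations. If one of them fills, then Theorem \ref{trees}(iv) applies to $T$.
\end{prop}

\begin{proof}
A minimal sublamination has no periodic leaf. Like every infinite subshift, it therefore has two distinct leaves with a common end. This end determines the sublamination, and by Theorem \ref{trees}(iii) it lies in one of finitely many orbits.

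Now let $\Lambda\subset L(T)$ be minimal and filling. Suppose that a proper free factor $H$ acts with dense orbits on its minimal subtree $T_H$. By minimality $H$ carries no leaf of $\Lambda$, so we have $O,O_0,D$ as above. Let $\pi:\partial A\to\widehat T_H$ be $\Q$ followed by the retraction. It is continuous and $H$-equivariant, and it takes equal values at the ends of a leaf. Put $W=\pi(O_0)$.

Let $\Sigma\subset\widehat T_H$ consist of the points with at least three $\Q$-preimages and the points at which a component of $\widehat T\setminus\widehat T_H$ is attached. This set is countable. Since $\Q(\partial H)=\widehat T_H$, a point of $\pi(O)\setminus\Sigma$ has exactly one $\pi$-preimage in $O$ and exactly one in $\partial H$.

{\it The set $W$ contains no arc $J$.} If it did, $J\cap hJ$ would be countable for every $h\ne1$ in $H$, hence at most a point. For any basis $\A$ of $H$ and $y\in T_H$, translates of the arcs $[y,ay]$, $a\in\A$, cover $T_H$. So the length of $J$ would be at most $\mu(\A,T_H)$, contradicting Theorem \ref{trees}(i). It follows that finite unions of translates of $W$ are compact and totally disconnected.

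Fix $w\in W$. Let $I$ be the set of elements of $H$ reached from $1$ by successive right multiplications by elements of $D$, passing only through elements $h$ with $w\in hW$.

{\it The set $I$ is finite.} Otherwise it contains an infinite injective path with steps in $D$. There are then a finite set $D'\subset H$ and a ray in a Cayley tree of $H$ such that $w\in gD'W$ for every vertex $g$ of the ray. Consider the lines of this tree for which some point $w'$ lies in $gD'W$ for every vertex $g$ of the line. By compactness they form a lamination of $H$. By continuity, $\pi$ maps both ends of such a line to $w'$, and so $w'\in\Sigma$. The fibers of $\Q$ are finite, so this lamination is countable. It therefore has a periodic leaf, which contradicts freeness of the action.

Choose a clopen neighborhood $V$ of $w$ in $IDW$ that misses $(ID\setminus I)W$. Then $IO_0\cap\pi^{-1}(V)$ is nonempty, compact, open and saturated. This contradicts Lemma \ref{sat}.
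\end{proof}

\section{Ending Laminations of Generic Geodesics}

Throughout this section we assume condition (2). Finiteness of stabilizers gives
\begin{equation}\label{proper}
\|g\|_\gamma\to\infty\ \text{ as }|\gamma|\to\infty,\qquad\text{for every }g\ne1.
\end{equation}

Let $\Omega\subset S^{\mathbb Z}$ be the compact set of sequences $\omega$ for which the path $\gamma_0=1$, $\gamma_{t+1}=\gamma_t\omega_t$ is a geodesic. Let $\theta$ be the shift. The following notions refer to a given $\omega$.

\defn A free factor $A$ is {\bf active} if there is $c>0$ such that, for every $L$, some tower in $A$ of height $L$ and constant $c$ has level $p(X_t)$ eventually $L$ in one direction of time and eventually $0$ in the other.

\defn A segment $W\subset X_t$ is forward {\bf $K$-loaded} if it contains $BU$, where $B\ni1$ is a finite set generating a finite index subgroup of an active factor, and $U\subset X_t$ is a segment with $|U^s|\ge K$ for all $s\ge t$. A segment $\sigma$ is forward {\bf fertile} if, for every $K$, there are arbitrarily large $t$ for which $\sigma^t$ is forward $K$-loaded. It is forward {\bf growing} if $|\sigma^t|\to\infty$ as $t\to+\infty$. The backward notions are obtained by reversing time.

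\defn The {\bf ending lamination} $\Lambda(\omega)$ is the set of lines that contain no backward growing segment.
\medskip

By (T1) and (T3), whether a line contains a growing or a fertile segment does not depend on the time at which it is realized. These are open conditions on lines.

Fix an ergodic invariant probability measure on $\Omega$. We freely pass to ergodic invertible extensions $(Z,\nu,\theta)$ of this system, and we ignore null sets. An object depending measurably on $z\in Z$ is {\it stationary} if its value at $\theta^tz$ is the image under $\gamma_t^{-1}$ of its value at $z$. Here $G$ acts on $F$ by conjugation. A stationary nonempty finite set has a stationary element on a finite extension. By {\it recurrence} we mean that a finite measurable function of $z$ is bounded along $\theta^tz$ for some sequence $t\to+\infty$.

All the constructions below are measurable. Segments, towers and finitely generated subgroups form countable sets, and the conditions on them are Borel. In Proposition \ref{canon}, the relations $\Q(\xi)=x$ and $\xi\in O_d$ are Borel in $(T,\xi)$, being expressed by Gromov products of orbit points. The countable set $E$ is enumerated by Borel functions, by the Lusin--Novikov theorem, and the condition $d\in N(V)$ is analytic. The finite sets in Proposition \ref{indec} are enumerated in the same way.

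\begin{lemma}\label{stat}
There is no stationary nonempty finite set of nontrivial conjugacy classes. If the conjugacy class of a free factor $A$ is stationary, then $A$ has rank at least three and $\liminf_{|t|\to\infty}\psi_A(\gamma_t)/|t|>0$. Moreover the number $v_t$ of edges of $X_t(A)/A$ is $e^{o(|t|)}$.
\end{lemma}

\begin{proof}
A stationary object with countably many possible values returns to its initial value at a set of times with gaps $o(|t|)$, by the ergodic theorem. At these times $\gamma_t$ stabilizes it. This proves the first assertion. The rank bound follows, since factors of rank one and two have canonical classes (generators and commutators). At the return times, $\psi_A(\gamma_t)\ge c_A|t|-C_A$ and $v_t=v_0$. Both $\psi_A(\gamma_t)$ and $\log v_t$ are Lipschitz in $t$, which gives the rest.
\end{proof}

The next lemma plays the role of a stable manifold theorem. It passes from growth of very long segments to survival of bounded ones.

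\begin{lemma}\label{survive}
For each $a>0$ there are integers $N,D$ and $\epsilon>0$ with the following property. Let $m\ge1$. Let $J$ be a segment of a line at time $0$, sufficiently long in terms of $m$, with $d_{mN}(J)\ge e^{2amN}d_0(J)$. Then for at least $\epsilon m$ values $0\le j<m$, the line contains at time $jN$ a segment of length $3D$ whose traces at the times $iN$, $j\le i\le m$, are nonempty.
\end{lemma}

\begin{proof}
Given $N$, use (T3) to choose $D$ so that, $N$ steps later, the trace of a segment contains all of it except end pieces of original length $D$. Divide the line at time $jN$ into segments of length $D$, called $j$-cells. In this proof, mass means $d_{mN}$-length and is denoted by $M$. Shorten $J$ to a union of $0$-cells with $M(J)\ge e^{amN}d_0(J)$.

For $x\in J$, let $I_m$ be the $m$-cell containing $x$. Inductively, let $I_j$ be the union of the $j$-cells meeting $I_{j+1}$ and one more $j$-cell on each side. The trace of $I_j$ at time $(j+1)N$ contains $I_{j+1}$. Call $j$ {\it short} for $x$ if $I_{j+1}$ contains no endpoint of a $j$-cell. In that case $I_j$ is a segment of the required kind.

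Choose $x\in J$ at random, proportionally to mass. All cells used below lie within a bounded distance of $J$, so we may assume that they lie in an interval of mass at most $2M(J)$. Put $g_j=\log(M(I_j)/M(I_{j+1}))\ge0$. We have $M(I_m)=D$, and $I_0$ contains the $0$-cell of $x$. Jensen's inequality gives
\[ \sum_{j<m}\mathbb E\,g_j\ge\log\frac{M(J)}{d_0(J)}\ge aNm. \]

For an endpoint $y$ of a $j$-cell, let $V_y$ be the union of the four $j$-cells around $y$. If $j$ is not short, then $I_j\subset I_{j+1}\cup V_y\cup V_{y'}$ for some endpoints $y,y'\in I_{j+1}$. If moreover $e^{g_j}>1+2u$, then for one of these points, say $y$, the mass between $x$ and $y$ is less than $M(V_y)/u$. This has probability at most $\sum_y2M(V_y)/(uM(J))\le16/u$. Hence $\mathbb E[g_j;\ j\text{ not short}]\le C_1$, an absolute constant.

If $j$ is short, then $I_j$ extends at most $k=\lceil3\kappa^N\rceil$ of the $(j+1)$-cells to each side of the $(j+1)$-cell of $x$, and $I_{j+1}$ contains that cell. Summing over cells gives $\mathbb E[e^{g_j};\ j\text{ short}]\le4k+2$.

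So at least $(aN-C_1)m/(4k+2)$ indices are short for some $x$. Take $N>C_1/a$.
\end{proof}

\begin{prop}\label{leaf}
Every stationary lamination $\Lambda\subset\Lambda(\omega)$ has a leaf containing a forward fertile segment.
\end{prop}

\begin{proof}
Over all ergodic extensions, choose a stationary conjugacy class of free factors $A$ of least rank that carries a leaf of $\Lambda$. Let $\Lambda_A$ be the set of leaves with ends in $\partial A$. On any further extension, every stationary sublamination of $\Lambda_A$ fills $A$. Otherwise its smallest free factor system would provide a stationary factor of smaller rank.

\medskip
{\it Step 1: a stationary tree.} We use the averaging method of \cite{KL,Ho}. For a very small $A$-tree $T$, put $|T|_t=\sup_{1\ne g\in A}\|g\|_T/\|g\|_t$. The supremum is attained on a finite set that does not depend on $T$ \cite{Ho}, so it is continuous in $T$. Consider the bundle over $Z$ whose fiber is the compactified Outer space of $A$. The shift lifts to this bundle. The function $u=\log(|T|_0/|T|_{-1})$ is bounded, and it is continuous on fibers.

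Push $\nu$ forward by the section $T=X_{-n}(A)$, and average its images under $\theta^{-i}$ for $0\le i<n$. The integral of $u$ for this average is $\frac1n\int\psi_A(\gamma_{-n})\,d\nu$. By Lemma \ref{stat} and Fatou's lemma, these numbers have positive lower limit. The probability measures with marginal $\nu$ form a compact set for the weak topology defined by bounded measurable functions that are continuous on fibers. So the averages accumulate on an invariant measure, and some ergodic component of it has $\lambda=\int u>0$. On this extension we have a stationary projective class of trees $T$, with
\[ |T|_t=e^{\lambda t+o(|t|)}\qquad(t\to\pm\infty). \]

\medskip
{\it Step 2: $T$ has dense orbits and $\Lambda_A\subset L(T)$.} Below, $\epsilon_t$ denotes various quantities that decay exponentially as $t\to-\infty$. Apply Serre's lemma to the basis given by a maximal tree in $X_t(A)/A$. This gives an equivariant map $h_t:X_t(A)\to T$ with Lipschitz constant at most $4v_t|T|_t$. Thus $\operatorname{Lip}(h_t)v_t\le\epsilon_t$, and $T$ has dense orbits.

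The bounded cancellation constant of $h_t$ is at most $\operatorname{Lip}(h_t)v_t$ \cite[Lemma 3.1]{BFH}. Passing to limits, $h_t$ maps a line $(\xi,\xi')$ into the $\epsilon_t$-neighborhood of $[\Q\xi,\Q\xi']$. It therefore maps the center of three ends within $\epsilon_t$ of the center of their $\Q$-images. Every point of a line in $X_t(A)$ is within $v_t$ of a branch point, which is the center of the ends of the line and a third end. The quasi-isometry $X_t\to X_{t-1}$ preserves centers up to bounded error. So, with the identifications of (T3), $h_t$ and $h_{t-1}$ differ by at most $\epsilon_t$ along the line.

Suppose $\Q\xi\ne\Q\xi'$. The image of the line $(\xi,\xi')$ contains the open arc between these two points. So there is $\rho>0$ such that, at any time $t_0$, the line has a segment $J_{t_0}$ whose endpoints have images at least $2\rho$ apart. Obtain $J_{t-1}\subset J_t^{t-1}$ from $J_t$ by removing end pieces of bounded length. At each step the images of the endpoints move by at most $\epsilon_t$. If $t_0$ is sufficiently negative, they stay at least $\rho$ apart. Then $|J_t|\ge\rho/\operatorname{Lip}(h_t)\to\infty$, and $J_{t_0}$ is backward growing. Hence $(\xi,\xi')\notin\Lambda_A$.

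\medskip
{\it Step 3: $T$ is free and indecomposable.} Suppose the action is not free. Take the sublamination of $\Lambda_A$ carried by point stabilizers if it is nonempty, and $\Lambda_A$ otherwise. It is stationary, so it fills. Proposition \ref{canon} then contradicts Lemma \ref{stat}. So the action is free. By Proposition \ref{indec}, on a finite extension we can choose a stationary minimal lamination $\Lambda_0\subset\Lambda_A$. It fills, so Theorem \ref{trees}(iv) applies, with minimal lamination $\Lambda_0$.

\medskip
{\it Step 4: $\Lambda_0$ has a forward growing segment.} Put
\[ \beta_n(z)=\log\limsup_{d_0(J)\to\infty}d_n(J)/d_0(J), \]
where $J$ runs over leaf segments of $\Lambda_0$. This is a subadditive cocycle with $|\beta_n|\le n\log\kappa$. By Kingman's theorem, $\beta_n/n$ tends to a constant $\beta$ almost everywhere and in $L^1$. We claim that $\beta>0$.

Fix $N$. By Theorem \ref{trees}(iv), a leaf segment of $L(T)$ is a union of at most two leaf segments of $\Lambda_0$ and a bounded piece. So for some $k=k(z)$, every leaf segment $J$ of $L(T)$ of length $k$ has $d_N(J)\le2e^{\beta_N}k$, in any line that contains it. By Theorem \ref{trees}(ii) there is $\eta(z)>0$ such that, if $1\neq g\in A$ and $\|g\|_T<\eta|T|_0$, all segments of length $k$ on the axis of $g$ are of this kind. For such $g$ we get $\|g\|_N\le2e^{\beta_N}\|g\|_0$.

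Now $|T|_t\to\infty$ as $t\to+\infty$. Hence for every $\eta_0>0$ and every $g\ne1$ in $A$,
\[
\limsup_{t\to+\infty}\frac{\log\|g\|_t}{t}\le\lim_{m\to\infty}\frac1{mN}\sum_{j<m}\Phi(\theta^{jN}z),
\]
where $\Phi=\log2+\max(\beta_N,0)+N(\log\kappa)\mathbf 1_{\{\eta<\eta_0\}}$. If $\beta\le0$, the integral of the right side can be made arbitrarily small by the choice of $N$ and $\eta_0$. Then all elements of $A$ grow subexponentially. By Serre's lemma so does $e^{\psi_A(\gamma_t)}$, which contradicts Lemma \ref{stat}. This proves the claim.

Take $N,D,\epsilon$ from Lemma \ref{survive} with $a=\beta/3$. Let $Z_R$ be the set of $z$ for which some leaf segment of $\Lambda_0$ of length $3D$ at time $0$ has nonempty traces at times $N,2N,\dots,RN$. For large $m$, at least $\epsilon m-R$ of the points $\theta^{jN}z$ with $j<m$ lie in $Z_R$. So $\nu(Z_R)\ge\epsilon$ for all $R$.

There are finitely many orbits of segments of length $3D$. Thus, with positive probability, some leaf segment $U$ has nonempty trace at all times $jN\ge0$. By minimality, a longer leaf segment $\sigma$ contains $U$ and $gU$ for some $g\ne1$. Then $|\sigma^{jN}|\ge\|g\|_{jN}$, so $\sigma$ is forward growing by \eqref{proper} and (T3). By ergodicity such a segment exists almost surely.

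\medskip
{\it Step 5: loading.} Given $K$, enlarge $\sigma$ to a leaf segment $U$ with $|U^s|\ge K$ for all $s\ge0$. By minimality, translates $g_iU$ with $i\in\mathbb Z$, $g_i\in A$ and $g_0=1$ occur along its leaf with bounded gaps. The elements $g_i^{-1}g_{i+1}$ take finitely many values. So the $g_i$ generate a finitely generated subgroup that carries the leaf, and by Theorem \ref{trees}(iv) it has finite index in $A$. We obtain a finite set $B\ni1$ generating this subgroup and a leaf segment $W\supset BU$. By minimality again, there is $l$ such that every leaf segment of length $l$ contains an $A$-translate of $W$.

By recurrence, applied to $l$, it follows that $\sigma$ is forward fertile as soon as $A$ is active.

\medskip
{\it Step 6: $A$ is active.} Take $K=1$ in Step 5. Choose a basis $\A$ of $A$, and $n_*$ with $|U^n|\ge l$ for all $n\ge n_*$. There is a set $Z_*$ of positive measure on which all the data $A,\A,U,B,W,l,n_*$ are constant. Let $c$ be the constant in \eqref{disp} for $B$ and $\A$.

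At each time $n$ with $\theta^nz\in Z_*$ we get transported data $U(n)$, $W(n)$, $B(n)$, $\A(n)$ in $A$. If $n'\le n-n_*$ are two such times, then $U(n')^n$ contains an $A$-translate of $W(n)$. Choose such times $n_L<\dots<n_1$, at least $n_*$ apart. Translate the data successively so that $W(n_{j-1})\subset U(n_j)^{n_{j-1}}$. Let $\sigma_j$ be the block obtained by intersecting the sides of $U(n_j)$ with $\partial A$. With $B_j=B(n_{j-1})$ and $\A_j=\A(n_{j-1})$, this is a tower of constant $c$. Its level is $L$ at all times $s\ge n_1$.

Let $\tau$ be the block obtained in the same way from $W(n_L)$. For each visit $n'\le n_L-n_*$ to $Z_*$, a translate of $\tau$ is $\preceq$ the block obtained from $U(n')$. So $|\tau^{n'}|$ is bounded. The visits have gaps $o(|n'|)$, and (T3) gives $|\tau^s|\le e^{o(|s|)}$ as $s\to-\infty$. On the other hand, if $\sigma_L^s\ne\emptyset$ then $|\tau^s|\ge c\,\mu(\A(n_L),X_s)$, which is exponentially large by Lemma \ref{stat}. So the level is $0$ at all sufficiently negative times.
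\end{proof}

\begin{theorem}\label{generic}
For every invariant probability measure on $\Omega$ and almost every $\omega$, there is $K$ such that every segment of length $K$ in $X_0$ is forward or backward fertile.
\end{theorem}

\begin{proof}
We may assume the measure is ergodic. The leaves of $\Lambda(\omega)$ with no forward fertile segment form a stationary closed set, which is empty by Proposition \ref{leaf}. So every line contains a segment that is forward fertile or backward growing. By compactness there is $K=K(\omega)$ such that every segment of length $K$ at time $0$ is of one of these two kinds. Choose $K'(\omega)$ so that those of the second kind have nonempty traces at all times $s\le-K'$.

Let $\sigma\subset X_0$ be forward growing. By recurrence there are arbitrarily large $n$ at which $K(\theta^n\omega)$ and $K'(\theta^n\omega)$ are bounded. For such a large $n$, the trace $\sigma^n$ contains more than $|\sigma|$ disjoint segments of length $K(\theta^n\omega)$. By (T1) and (T2), one of them has empty trace at time $0$. It is therefore forward fertile, and so is $\sigma$.

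Reversing time, we see that backward growing segments are backward fertile. The theorem follows.
\end{proof}

\section{Extensions of Free Groups}

We now pass from generic geodesics to all geodesics.

\begin{prop}\label{uniform}
Assume (2). There are $K_0$ and $a>0$ with the following property. If $\gamma_0,\dots,\gamma_n$ is a geodesic and $\sigma$ is a block with $|\sigma^t|\ge K_0$ for $0\le t\le n$, then $\max(|\sigma^0|,|\sigma^n|)\ge e^{an}$.
\end{prop}

\begin{proof}
Otherwise, for every $i$ there are a geodesic of length $n=n_i$ and a block $\sigma$ with
\begin{equation}\label{bad}
|\sigma^t|\ge i\quad(0\le t\le n),\qquad|\sigma^0|,|\sigma^n|<e^{n/i}.
\end{equation}
Then $n_i\to\infty$. Extend the words of these geodesics arbitrarily to elements of $S^{\mathbb Z}$. After passing to a subsequence, the uniform measures on their first $n_i$ shifts converge to an invariant measure on $\Omega$.

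\medskip
{\it Step 1: choice of constants.} By Theorem \ref{generic} there is $K$ such that, on a set of measure greater than $3/4$, every segment $u$ of length $K$ at time $0$ has a forward or backward $K$-loaded trace. There are finitely many $F$-orbits of such $u$. On a subset of measure greater than $2/3$, the times of these traces and their data $U,B,A$ come from a finite list, and one constant $c$ serves for all the active factors $A$.

Let $C$ be given by Proposition \ref{compare}, and put $L=30C+9$. On a subset $\Omega'$ of measure greater than $1/2$, we can also take the towers of height $L$ from a finite list, and find $r$ with two further properties. The loaded traces occur at times in $[-r,r]$, and the levels have their limiting values at all times $s$ with $|s|\ge r$.

Let $R$ be a large integer. All other constants will be independent of $R$, and $i$ is taken large after $R$ is fixed. The sequences that agree with an element of $\Omega'$ on $[-R,R]$ form a clopen set of measure greater than $1/2$. So for at least $n/4$ times $t\in[n/10,9n/10]$, the $t$-th shift of our word lies in this set. Call these times {\it good}.

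For a segment $u$ of length $K$ at time $t$, its {\it span} is the largest interval of times in $[0,n]$ that contains $t$ and on which $|u^s|\ge K$ whenever $|s-t|>r$. Let $D(t)$ be the least length of the span of a subsegment of $\sigma^t$ of length $K$, and let $u_t$ attain it.

For good $t$, transport the data of $u_t$ from the finite list. We obtain a time $t'$ with $|t'-t|\le r$, a segment $U_t\subset X_{t'}$, a set $B_t$ with $B_tU_t\subset u_t^{t'}$, and a tower. The traces of $U_t$ have length at least $K$ on an interval of length at least $R-r$ containing $t'$. Write $p_t(s)$ and $\mu_t(s)$ for the level and size of the tower in $X_s$. Replacing $p_t$ by $L-p_t$ if necessary, we have
\[ p_t=0\text{ on }[t-R,t-r],\qquad p_t=L\text{ on }[t+r,t+R]. \]
The lists are finite. So by \eqref{proper}, $\mu_t(s)\to\infty$ uniformly as $|s-t|\to\infty$. By \eqref{disp} there is $c_0>0$ such that
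\begin{equation}\label{long}
U_t^s\ne\emptyset\quad\Longrightarrow\quad|u_t^s|\ge c_0\mu_t(s).
\end{equation}

\medskip
{\it Step 2: many of the sizes grow exponentially.} The Cayley trees $Y_j$ of the tower at $t$ map to $X_t$ by uniform quasi-isometries. By Lemma \ref{level}(b) there is $r_1\ge r$ such that, for good times $t,v$ with $|t-v|\ge r_1$, the levels of the tower at $v$ in these trees are within $1$ of $p_v(t)$.

Choose a set $I$ of at least $\delta n$ good times, pairwise at least $r_1$ apart, whose factors have the same color. Here $\delta>0$ depends only on $r_1$ and the number of colors. For $t\ne v$ in $I$ and any time $s$, Proposition \ref{compare} gives
\begin{equation}\label{double}
|p_v(s)-p_v(t)|>C\quad\Longrightarrow\quad\mu_t(s)\ge2\mu_v(s).
\end{equation}
The conclusion cannot hold for both orders of $t$ and $v$. So the functions $p_t$ satisfy the alternative in Lemma \ref{count}.

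Borrowing a term from \cite{Go}, call $t\in I$ a {\it pivot} if $p_t<L/3$ on $[0,t-r]$ and $p_t>2L/3$ on $[t+r,n]$. Let $M=\lceil4/\delta\rceil$, and let $\Sigma$ be the set of multiples of $M$ in $[0,n]$. If $R$ is large, each $p_t$ takes the values $0$ and $L$ on $\Sigma$. Also, by Lemma \ref{level}(b), $|p_t(s)-p_t(s')|\le1$ whenever $|s-s'|\le M$ and $|s-t|>R$. Hence if $t$ is not a pivot, $p_t$ takes the value $L/3-1$ or $2L/3+1$ on $\Sigma$ as well. By Lemma \ref{count}, at most $n/M+1$ elements of $I$ fail to be pivots. So there are at least $\delta n/2$ pivots.

Discard each pivot $t$ for which some interval $J\subset[0,n]$ with endpoint $t$ contains fewer than $\delta|J|/8$ pivots. The discarded pivots are covered by a family of such intervals with multiplicity at most two, so there are at most $\delta n/4$ of them.

Let $t$ be one of the remaining pivots, of which there are at least $\delta n/4$, and let $s\in[0,n]$. Among the pivots between $t$ and $s$, at most one is at distance less than $r$ from $s$. Applying \eqref{double} to consecutive pairs of the others gives
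\begin{equation}\label{exp}
\mu_t(s)\ge2^{\delta|s-t|/8-2}.
\end{equation}

\medskip
{\it Step 3: such times are rare.} Let $t$ satisfy \eqref{exp} for all $s$. Let $[b,f]\subset[0,n]$ be the largest interval containing $t'$ on which $|U_t^s|\ge K$, and put $d=f-b\ge R-r$. For $s\in[b+r,f-r]$, the span of any subsegment of $U_t^s$ of length $K$ lies in $[b,f]$. Thus
\begin{equation}\label{small}
D(s)\le d\qquad(b+r\le s\le f-r).
\end{equation}

Let $x$ be the endpoint of $[b,f]$ farther from $t$, and put $\rho=|x-t|\ge d/2$. By \eqref{long} and \eqref{exp}, $|u_t^x|\ge c_02^{\delta\rho/8-2}$. Fix $0<c_1<1$ with $c_1(1+\log\kappa)<\delta(\log2)/8$. For large $R$, (T3) gives
\[ |u_t^s|\ge e^{c_1\rho}\ge K\qquad(s\in[0,n],\ |s-x|\le c_1\rho). \]
This range of $s$ contains neither $0$ nor $n$. If it did, we would have $\rho\ge n/20$, contradicting \eqref{bad} for large $i$. So the span of $u_t$ contains $[b,f]$ and $\lfloor c_1\rho\rfloor$ further steps beyond $x$. With $\lambda=1+c_1/3$, we get $D(t)\ge\lambda d$.

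Choose $j$ with $d\le\lambda^j<\lambda d$, and put $E_j=\{s:D(s)\le\lambda^j\}$. Then $t\notin E_j$. By \eqref{small}, $t$ is within $2r$ of a maximal interval of $E_j$ of length at least $d-2r\ge\lambda^{j-1}/2$. There are at most $2n\lambda^{1-j}$ such intervals, and each has at most $4r$ outside points within $2r$ of it. Therefore
\[ \frac{\delta n}4\le\sum_{j:\,\lambda^j\ge R-r}8rn\lambda^{1-j}\le\frac{8r\lambda^2}{(\lambda-1)(R-r)}\,n. \]
This is false for large $R$.
\end{proof}

\begin{theorem}\label{main}
Let $1\to F\to G\to\Gamma\to1$ be an exact sequence of finitely generated groups, with $F$ free and nonabelian. Then conditions (1), (2) and (3) of the Introduction are equivalent.
\end{theorem}

\begin{proof}
(2)$\Rightarrow$(1). We first find $k,n$ with the following property: along any geodesic $\gamma_{-n},\dots,\gamma_n$, every segment $u$ of length $k$ at time $0$ satisfies $\max_\pm|u^{\pm n}|\ge12k$.

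Consider the largest interval around $0$ on which $|u^t|\ge K_0$. If it contains neither $-n$ nor $n$, then by (T3) the traces at its ends have length at most $\kappa(K_0+2\kappa)$. Proposition \ref{uniform} then bounds the length of the interval, which by (T3) is impossible for large $k$. Fix such a $k$, and choose $n$ with $e^{an}\ge12k$. Proposition \ref{uniform}, applied on $[0,n]$ or on $[-n,0]$, gives the property.

A segment $\sigma$ with $|\sigma|\ge k$ contains at least $|\sigma|/2k$ disjoint segments of length $k$. At least half of them grow in the same direction. By (T1) and (T2),
\begin{equation}\label{flare}
\max(|\sigma^{-n}|,|\sigma^n|)\ge3|\sigma|.
\end{equation}

Applied to long segments of an axis, this gives $\max_\pm\|g\|_{\pm n}\ge3\|g\|_0$ for $g\neq1$. So no closed path in $\Gamma$ has all its cyclic subpaths of length $2n$ geodesic, since $\|g\|_t$ attains a maximum along such a path. Dehn's algorithm therefore applies, and $\Gamma$ is hyperbolic.

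The Cayley graph of $G$ is a metric graph bundle over that of $\Gamma$, and its fibers are regular trees. By \cite[Theorem 4.3]{MS}, such a bundle over a hyperbolic base is hyperbolic if it flares. This means that two quasi-isometric lifts of a geodesic, with given constants, whose fiber distance at time $0$ is large enough, are farther apart by a definite factor at one of two fixed times $\pm n$. Let $\sigma$ join the two lifts at time $0$. Their fiber distances at times $\pm n$ differ from $|\sigma^{\pm n}|$ by a bounded amount. So \eqref{flare} gives flaring, and $G$ is hyperbolic.

\smallskip
(1)$\Rightarrow$(3). The group $\Gamma$ is hyperbolic by \cite{Mo}. Let $G$ be $\delta$-hyperbolic, with $\delta\geq 1$, and let $1\ne g\in F$. Since $\langle g\rangle$ is a quasigeodesic, there are $m,D$ such that, for every $x\in G$, a geodesic from $x$ to $g^mx$ passes within $D$ of $\langle g\rangle$. Take $x$ on the axis of $g$ in $X_\gamma$. The axis joins $x$ to $g^mx$ and stays at distance $|\gamma|$ from $F$. Exponential divergence \cite[III.H.1.6]{BrH} gives
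\begin{equation}\label{div}
m\|g\|_\gamma\ge2^{(|\gamma|-D-1)/\delta}.
\end{equation}
Applying this to the powers of $\gamma$ gives (3), with $c=(\log2)/\delta$.

\smallskip
(3)$\Rightarrow$(2). An infinite subgroup of $\Gamma$ contains an element with $|\gamma|_\infty>0$. So nontrivial conjugacy classes have finite stabilizers. For $\gamma\in\Gamma_A$ and $g\in A$ we have $\|g\|_{\gamma^n}\le e^{n\psi_A(\gamma)}\|g\|$, and hence $\psi_A(\gamma)\ge c|\gamma|_\infty$.

We pass to word length as in \cite{DGLM}. Suppose $\gamma_i\in\Gamma_A$ and $c|\gamma_i|-\psi_A(\gamma_i)\to\infty$. We may assume that $\gamma_i\to\xi$ and $\gamma_i^{-1}\to\eta$ in $\partial\Gamma$. Some $f\in\Gamma_A$ satisfies $f^{-1}\eta\ne\xi$. Otherwise $\Gamma_A$ would fix $\xi=\eta$, so it would be virtually cyclic and fix both of its ends, which forces $\xi\neq\eta$. Now $\gamma_if$ and its inverse tend to different points, so $|\gamma_if|_\infty\ge|\gamma_i|-O(1)$. Thus
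\[ \psi_A(\gamma_i)\ge\psi_A(\gamma_if)-O(1)\ge c|\gamma_i|-O(1), \]
a contradiction.
\end{proof}

\noindent{\bf Remark:} The proof uses neither \cite{Br} nor \cite{DT}, and their hyperbolicity theorems are special cases. An atoroidal automorphism grows exponentially on each periodic free factor, because a polynomially growing automorphism has a periodic conjugacy class \cite{BH}. If $\Gamma$ quasi-isometrically embeds in the free factor graph, then $\Gamma_A$ is finite for $A\ne F$. The inequality for $A=F$ holds because Outer space projects to that graph in a coarsely Lipschitz way.

\medskip
Finally, hyperbolicity passes from invariant free factors to the whole group, with no metric hypothesis on the rest of the action.

\begin{cor}
Suppose every nontrivial conjugacy class of $F$ has finite stabilizer in $\Gamma$. Let $A_1,\dots,A_k$ be nonabelian free factors with $\Gamma$-invariant conjugacy classes, such that the induced extensions of the $A_i$ by $\Gamma$ are hyperbolic. If every free factor $A$ with $\Gamma_A$ infinite meets a conjugate of some $A_i$ nontrivially, then $G$ is hyperbolic.
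\end{cor}

\begin{proof}
Given such an $A$, choose $1\ne g\in A$ conjugate into some $A_i$. Apply \eqref{div} in the extension of $A_i$. Since $A_i$ is undistorted in $F$, the length $\|g\|_\gamma$ grows exponentially in $|\gamma|$. So (2) holds.
\end{proof}

\end{document}
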